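\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\supp}{\mathrm{supp}}

\begin{document}

\title{Converses to H\"older stability in the $C^r$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stability conjecture, Axiom A, strong transversality condition, H\"older conjugacy, partial hyperbolicity.}

\subjclass[2020]{37C20; 37D20; 37D30.}

\begin{abstract}
We prove two forms of the $C^r$ stability conjecture for every $1\leq r\leq\infty$. First, a $C^r$ diffeomorphism of a compact manifold satisfies Axiom A and the strong transversality condition if and only if its product with an Anosov diffeomorphism is $C^r$ structurally stable. Second, a partially hyperbolic diffeomorphism with oriented one-dimensional center satisfies these two conditions if it is bi-H\"older conjugate to all its $C^r$ small perturbations.
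\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $M$ and $N$ are compact smooth manifolds without boundary, and $r\in\{1,2,\dots,\infty\}$. A diffeomorphism $f\in\Diff^r(M)$ is \emph{$C^r$ structurally stable} if every $g$ in some $C^r$ neighborhood of $f$ has the form $hfh^{-1}$ with $h$ a homeomorphism. We call $f$ an \emph{AS diffeomorphism} if it satisfies Axiom A and the strong transversality condition. The first condition means that the nonwandering set $\Omega(f)$ is hyperbolic and is the closure of the periodic points. The second means that the stable and unstable manifolds of its points meet transversally.

The \emph{$C^r$ stability conjecture} of Palis and Smale \cite{PS} states that $f$ is $C^r$ structurally stable exactly when it is AS. Robbin and Robinson \cite{R1,R2} proved that AS diffeomorphisms are stable, and Ma\~n\'e \cite{Ma} proved the converse for $r=1$. An \cite{An} showed that a $C^2$ AS diffeomorphism is even \emph{H\"older stable}: for every $C^1$ small perturbation, $h$ can be taken H\"older on all of $M$. Thus H\"older stability characterizes the $C^2$ AS diffeomorphisms, but the converse half of this statement rests on Ma\~n\'e's theorem and needs all $C^1$ small perturbations. Ma\~n\'e's proof uses closing lemmas and perturbations of the derivative along an orbit, and these perturbations are not $C^2$ small. See \cite{Be} for a survey of the problem for $r\geq2$.

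We prove two converses in which only $C^r$ small perturbations are allowed, for arbitrary $r$. The first applies to every diffeomorphism, in every dimension, and asks nothing of the conjugacies.

\begin{theorem}\label{T:product}
Let $f\in\Diff^r(M)$, and let $A\in\Diff^r(N)$ have a transverse homoclinic orbit. If $f\times A$ is $C^r$ structurally stable, then $f$ satisfies Axiom A and the strong transversality condition.
\end{theorem}

\begin{corollary}\label{C:product}
(i) Let $A$ be a $C^r$ Anosov diffeomorphism. Then $f\in\Diff^r(M)$ is AS if and only if $f\times A$ is $C^r$ structurally stable. For $r\geq2$ this is also equivalent to the H\"older stability of $f\times A$.\\
(ii) The $C^r$ stability conjecture holds for every product of two $C^r$ diffeomorphisms each of which has a transverse homoclinic orbit. For $r\geq2$ this includes all products of two surface diffeomorphisms of positive topological entropy.\\
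(iii) The $C^r$ stability conjecture holds on all compact manifolds if and only if every product of two $C^r$ structurally stable diffeomorphisms is $C^r$ structurally stable.
\end{corollary}

The second converse concerns $f$ itself. Let $R(f)$ denote the chain recurrent set. We say that $f$ has an \emph{oriented one-dimensional center} if $R(f)$ is a finite disjoint union of compact invariant sets, each of which either is hyperbolic or carries a dominated splitting $E^s\oplus E^c\oplus E^u$ of the following kind. The bundle $E^s$ is uniformly contracted, $E^u$ is uniformly expanded, and $E^c$ is a line bundle with an orientation preserved by $Tf$. This is a $C^1$ open condition. It holds in particular for partially hyperbolic diffeomorphisms of $M$ that preserve an orientation of a one-dimensional center bundle.

\begin{theorem}\label{T:holder}
Let $f\in\Diff^r(M)$ have an oriented one-dimensional center. Suppose that every $g$ sufficiently $C^r$ close to $f$ equals $hfh^{-1}$ for some homeomorphism $h$ whose inverse is H\"older. Then $f$ satisfies Axiom A and the strong transversality condition.
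\end{theorem}

No uniformity is required of the H\"older exponents or constants, and $h$ need not be close to the identity. Without the H\"older hypothesis we obtain the following. For a periodic point $p$ of $f$, let $\chi(p,f)$ be the least absolute value of its Lyapunov exponents.

\begin{theorem}\label{T:plain}
Let $f\in\Diff^r(M)$ be $C^r$ structurally stable and have an oriented one-dimensional center. Then\\
(i) periodic points in the same chain recurrence class have the same stable dimension;\\
(ii) every ergodic measure is a weak$^*$ limit of measures on periodic orbits in its chain recurrence class;\\
(iii) $f$ is AS if and only if $\inf_p\chi(p,f)>0$.
\end{theorem}

The closest earlier result to Theorem \ref{T:product} is due to Franks \cite{Fr}. He characterized $C^2$ AS diffeomorphisms by their stability under arbitrary time-dependent $C^1$ perturbations. In Theorem \ref{T:product} the hypothesis is the ordinary $C^r$ structural stability of one diffeomorphism. Realizing compositions of several maps by a skew product over a horseshoe is a device familiar from the work of Gorodetski and Ilyashenko \cite{GI}.

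The stability conjecture for partially hyperbolic diffeomorphisms with one-dimensional center was posed as a problem by Gan and Shi \cite[Problem 2]{GS}. Theorem \ref{T:holder} solves its H\"older version in the oriented case. We perturb by pushing along the center, which is the method of the $C^r$ closing lemmas of Gan--Shi \cite{GS} and Shi--Wang \cite{SW}, and our inequality \eqref{E:forward} is a version of their estimate that such a push moves orbits forward. A H\"older conjugacy to a hyperbolic map does not by itself imply hyperbolicity, as Gogolev \cite{Go} has shown.

These results do not settle the stability conjecture for an arbitrary diffeomorphism. We have not removed the factor $A$ from Theorem \ref{T:product}, nor the H\"older and orientation hypotheses from Theorem \ref{T:holder}. Note also that Theorem \ref{T:holder} uses $h^{-1}$, whereas \cite{An} controls $h$. For Anosov diffeomorphisms both maps are H\"older \cite[Theorem 19.1.2]{KH}.

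In Section 2 we use the factor $A$ to close any almost recurrent orbit segment of an iterate of $f$ by a single jump with prescribed derivative. A pigeonhole argument in the unit tangent bundle shows that the resulting loops are uniformly hyperbolic. This replaces Ma\~n\'e's perturbation lemmas, and Theorem \ref{T:product} follows in Section 3.

In Section 4 we compare two conjugate maps obtained from $f$ by pushing along the center, and bound center exponents in terms of the displacement of the conjugacy. In Section 5 we deduce that each ergodic measure becomes hyperbolic after almost every push, and we prove Theorems \ref{T:holder} and \ref{T:plain}.

\section{Uniform hyperbolicity of loops}

We use two results of Robinson \cite{R3}. A $C^r$ structurally stable diffeomorphism is \emph{Kupka--Smale}, that is, its periodic points are hyperbolic and their stable and unstable manifolds meet transversally. If it also satisfies Axiom A, then it is AS. Since $C^r$ structural stability is an open property, a $C^r$ structurally stable diffeomorphism has a whole neighborhood of Kupka--Smale diffeomorphisms.

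In this section and the next, $f$ and $A$ satisfy the hypotheses of Theorem \ref{T:product}.

\begin{lemma}\label{L:words}
There exist $k\geq1$ and a $C^r$ neighborhood $\mathcal U$ of the identity of $M$ with the following property. Put $g=f^k$ and $\varphi_0=id$, and let $\varphi_1,\varphi_2\in\mathcal U$. Let $a_n\in\{0,1,2\}$ and $z_n\in M$ satisfy $z_{n+1}=g\varphi_{a_n}(z_n)$ for $n\in\mathbb Z$. For $v_0\in T_{z_0}M$ define $v_n$ by $v_{n+1}=T(g\varphi_{a_n})v_n$.\\
(a) If the sequence $(a_n,z_n)$ is periodic, then the derivative along one period is a hyperbolic linear map.\\
(b) If $(a_n,z_n)$ is asymptotic to periodic sequences as $n\to+\infty$ and as $n\to-\infty$, then
$$T_{z_0}M=\{v_0:\lim_{n\to+\infty}v_n=0\}+\{v_0:\lim_{n\to-\infty}v_n=0\}.$$
\end{lemma}

\begin{proof}
By the Birkhoff--Smale theorem, $A$ has a compact invariant set on which it is conjugate to an irreducible subshift of finite type with positive entropy. The graph of this subshift has a vertex with two distinct first return paths $u$ and $w$. The three words $wwu^iwu^{4-i}$, $i=1,2,3$, have a common length $k$. In any concatenation of these words, the return $w$ occurs twice in a row only at the beginning of a word. So we obtain a compact set $\Lambda$ such that $A^k|_\Lambda$ is conjugate to the full shift on $\{0,1,2\}$ and the sets $\Lambda,A\Lambda,\dots,A^{k-1}\Lambda$ are pairwise disjoint. Let $\Lambda_i\subset\Lambda$ be the set of points whose zeroth symbol is $i$.

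For $i=1,2$ fix a smooth function $\beta_i:N\to[0,1]$ that equals $1$ near $\Lambda_i$ and vanishes near the rest of $\bigcup_jA^j\Lambda$. We take the two supports disjoint. Define
$$\psi_y(x)=\exp_x\Big(\sum_{i=1,2}\beta_i(y)\exp_x^{-1}\varphi_i(x)\Big),\qquad G(x,y)=(f\psi_y(x),Ay).$$
Then $G\to f\times A$ in the $C^r$ topology as $\varphi_1,\varphi_2\to id$. Choose $\mathcal U$ so small that $G$ is always a Kupka--Smale diffeomorphism.

For $y\in\Lambda_i$ we have $G^k(x,y)=(g\varphi_i(x),A^ky)$. Moreover $\psi_y$ is locally constant in $y$ near $\bigcup_jA^j\Lambda$, so $TG$ preserves the splitting $TM\oplus TN$ over this set. Let $y\in\Lambda$ have itinerary $(a_n)$. In case (a) the point $(z_0,y)$ is periodic for $G$, hence hyperbolic. In case (b) it lies in the stable manifold of a periodic point and in the unstable manifold of a periodic point. The tangent spaces of these manifolds consist of the vectors whose forward, respectively backward, iterates tend to $0$, and they span the whole tangent space. Taking components in $TM$ proves both assertions.
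\end{proof}

We fix $g=f^k$, $\mathcal U$, and a Riemannian metric on $M$. For a small $\rho>0$, call a linear map $L:T_yM\to T_xM$ \emph{admissible} if $d(x,y)\leq\rho$ and $L$ is within $\rho$ of the parallel transport along the shortest geodesic. By cutting off an affine map in normal coordinates, we can fix $\rho$ so that every admissible $L$ equals $T_y\varphi$ for some $\varphi\in\mathcal U$ with $\varphi(y)=x$.

A \emph{loop} is a triple $(x,n,L)$ with $n\geq1$ and $L:T_{g^n(x)}M\to T_xM$ admissible. Write $x_j=g^j(x)$, and let $\varphi_1\in\mathcal U$ realize $L$. Then $x_1,\dots,x_n$ repeat periodically under the maps $g\varphi_1,g,\dots,g$, where $g\varphi_1$ takes $x_n$ to $x_1$. By Lemma \ref{L:words}(a), the automorphism $L\circ T_xg^n$ of $T_xM$ is hyperbolic. Let $E^s_0,E^u_0$ be its stable and unstable subspaces, and put $E^\sigma_j=Tg^j(E^\sigma_0)$ for $0\leq j\leq n$ and $\sigma=s,u$. Note that $L(E^\sigma_n)=E^\sigma_0$. For a second loop we use the same notation with bars.

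\begin{lemma}\label{L:switch}
Let $(x,n,L)$ and $(\bar x,\bar n,\bar L)$ be loops. If $\bar x_i=x_j$ with $0<i\leq\bar n$ and $0\leq j<n$, then $\bar E^u_i+E^s_j=T_{x_j}M$.
\end{lemma}

\begin{proof}
Realize $L$ by $\varphi_1$ and $\bar L$ by $\varphi_2$. Consider the sequence that follows the second loop periodically for $n\leq0$, ending at $z_0=\bar x_i$, then passes by $g$ to $z_1=x_{j+1}$, and afterwards follows the first loop periodically. The two subspaces in Lemma \ref{L:words}(b) are $E^s_j$ and $\bar E^u_i$.
\end{proof}

The next lemma is the main step. Its constants do not depend on the length of the loop.

\begin{lemma}\label{L:uniform}
There exist $C>0$ and $\lambda\in(0,1)$ such that for every loop $(x,n,L)$ and all $0\leq a\leq b\leq n$,
\begin{equation}\label{E:uniform}
\begin{aligned}
|Tg^bv|&\leq C\lambda^{b-a}|Tg^av|&&\text{for }v\in E^s_0,\\
|Tg^av|&\leq C\lambda^{b-a}|Tg^bv|&&\text{for }v\in E^u_0.
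\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Choose $\delta\in(0,\frac12)$ with the following property. If two points of the unit tangent bundle $SM$ are $\delta$-close, then there is a linear isometry $O$ between their tangent spaces that takes the first vector to the second, and such that $(1+2\delta)^{\pm1}O$ are admissible.

Let $v\in E^s_0$ be nonzero, and put $v_j=Tg^jv$ and $e_j=v_j/|v_j|$. We claim that
\begin{equation}\label{E:return}
0<i<j<n,\quad d(e_i,e_j)\leq\delta\quad\Longrightarrow\quad|v_j|\leq(1-\delta)|v_i|.
\end{equation}
Suppose that this fails for some $i,j$. Take $O$ as above with $Oe_j=e_i$, and consider the second loop
$$(\bar x,\bar n,\bar L)=(x_i,\,j-i,\,(1+2\delta)O).$$
The vector $v_i$ is an eigenvector of $\bar L\circ Tg^{j-i}$, with eigenvalue greater than $(1+2\delta)(1-\delta)>1$. Hence $v_j\in\bar E^u_{\bar n}\cap E^s_j$. On the other hand, Lemma \ref{L:switch} applies at $x_j$, and also at $x_i$ with the two loops exchanged. It gives
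$$\bar E^u_{\bar n}+E^s_j=T_{x_j}M,\qquad E^u_i+\bar E^s_0=T_{x_i}M.$$
The dimensions of these four subspaces add up to $2\dim M$, so both sums are direct. This contradicts $v_j\neq0$ and proves \eqref{E:return}.

Partition $SM$ into $K$ cells of diameter at most $\delta$, and put $l=\max\{\Lip(g),\Lip(g^{-1})\}$. We first show that
\begin{equation}\label{E:bounded}
|v_b|\leq l^K|v_a|\qquad(0<a\leq b<n).
\end{equation}
Starting at time $a$, pass to the last time not exceeding $b$ at which $e_j$ lies in the same cell. By \eqref{E:return} the norm does not increase. If this time is less than $b$, take one more step, which multiplies the norm by at most $l$, and repeat. No cell is used twice, so we reach $b$ after fewer than $K$ single steps. This proves \eqref{E:bounded}.

Some cell contains $e_j$ for at least $(b-a)/K$ times $j\in[a,b]$. Apply \eqref{E:return} between consecutive visits to this cell, and \eqref{E:bounded} before the first visit and after the last. We get
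$$|v_b|\leq l^{2K}(1-\delta)^{(b-a)/K-1}|v_a|.$$
Allowing $a=0$ or $b=n$ changes only the constant. This is the first inequality in \eqref{E:uniform}.

For $v\in E^u_0$, the analogue of \eqref{E:return} has the conclusion $|v_i|\leq(1-\delta)|v_j|$. If it fails, the loop with $\bar L=(1+2\delta)^{-1}O$ has $v_i\in E^u_i\cap\bar E^s_0$, which is excluded by the same two direct sums. The counting argument, with time reversed, gives the second inequality.
\end{proof}

\section{Proof of Theorem \ref{T:product}}

We keep the notation of Section 2. The maps $f$ and $g=f^k$ have the same chain recurrent set, and a diffeomorphism satisfies Axiom A without cycles exactly when its chain recurrent set is hyperbolic. So it is enough to prove that $R(g)$ is hyperbolic and that its stable and unstable manifolds are transverse.

\begin{proof}[Proof of Theorem \ref{T:product}]
We first show that $\Omega(g)$ is hyperbolic. Let $x\in\Omega(g)$. There are points $y_m\to x$ and times $n_m\to\infty$ with $g^{n_m}(y_m)\to x$. For large $m$, parallel transport makes these segments into loops. Passing to a subsequence, we may assume that their spaces $E^s_0$ and $E^u_0$ converge to subspaces $F^s_x$ and $F^u_x$ of $T_xM$, whose dimensions add up to $\dim M$. The spaces $E^s_{n_m}$ and $E^u_{n_m}$ have the same limits.

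Pass to the limit in \eqref{E:uniform}, once near the beginning of the loops and once near their end. We find that \eqref{E:uniform} holds for $F^s_x$ and $F^u_x$ whenever $0\leq a\leq b$ or $a\leq b\leq0$. Thus nonzero vectors of $F^s_x$ decay exponentially in the future and grow exponentially in the past, and those of $F^u_x$ do the opposite. Hence $T_xM=F^s_x\oplus F^u_x$. Moreover $F^s_x$ is the set of all vectors with bounded forward orbit, and $F^u_x$ is the set of all vectors with bounded backward orbit. So the splitting is independent of the choices made, and it is invariant. Since $C$ and $\lambda$ do not depend on $x$, it is continuous, and $\Omega(g)$ is hyperbolic.

In particular the limit set $\mathcal L$ of $g$, the closure of the union of all $\alpha$- and $\omega$-limit sets, is hyperbolic. We now use the following standard facts \cite{Ne}, \cite[Chapters 2 and 8]{Sh}. A hyperbolic limit set is the closure of the periodic points, and it splits into finitely many basic sets. Every point of $M$ lies in a stable and in an unstable manifold of points of $\mathcal L$. If there is no cycle among the basic sets, then $R(g)=\mathcal L$.

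Suppose that $W^u(x)$ and $W^s(y)$ meet nontransversally at $z$, where $x,y\in\mathcal L$. Take periodic points $p$ near $x$ and $q$ near $y$. Compact pieces of invariant manifolds vary continuously in the $C^1$ topology. So there are $z'\in W^u(p)$ and $z''\in W^s(q)$ near $z$ whose tangent spaces are close to $T_zW^u(x)$ and $T_zW^s(y)$, respectively. If the approximation is good enough, there is an admissible $L:T_{z'}M\to T_{z''}M$ with
$$L(T_{z'}W^u(p))+T_{z''}W^s(q)\neq T_{z''}M.$$
Realize $L$ by $\varphi_1$, and take $z_0=z'$, $a_0=1$, and $a_n=0$ for $n\neq0$. This contradicts Lemma \ref{L:words}(b). So all these intersections are transverse.

Finally, suppose that there is a cycle among the basic sets, possibly of length one, whose connecting orbits lie outside $\mathcal L$. By transversality the unstable dimension does not increase along a connection, so it is constant on the cycle. The basic sets of the cycle together with the connecting orbits then form a hyperbolic chain transitive set. By the shadowing lemma the connecting orbits lie in the closure of the periodic points, a contradiction. Therefore $R(g)=\mathcal L$, and $f$ is AS.
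\end{proof}

\begin{proof}[Proof of Corollary \ref{C:product}]
A product of AS diffeomorphisms is AS, since its chain recurrent set and its invariant manifolds are products. It is therefore structurally stable by \cite{R2}, and H\"older stable by \cite{An} if it is $C^2$. An Anosov diffeomorphism is AS and has a transverse homoclinic orbit. Together with Theorem \ref{T:product} this gives (i).

For (ii), apply Theorem \ref{T:product} to each factor in turn. A $C^2$ surface diffeomorphism of positive entropy has a transverse homoclinic orbit by Katok's theorem \cite{Ka}.

For (iii), if the conjecture holds then stable diffeomorphisms are AS, and so their products are stable. Conversely, if products of stable diffeomorphisms are stable, then (i) shows that every stable diffeomorphism is AS.
\end{proof}

\section{Displacement along the center}

From now on $f\in\Diff^r(M)$ is $C^r$ structurally stable and has an oriented one-dimensional center. Choose disjoint compact neighborhoods of the pieces of $R(f)$. Let $U^h$ be the union of those around the hyperbolic pieces, and $U^c$ the union of the others. Use a Riemannian metric adapted to the splitting \cite{Gou}, and let $e$ be the positively oriented unit vector field in $E^c$. Take a smooth vector field $X$ on $M$ that is close to $2e$ on $R(f)\cap U^c$. Let $X_t$ be its flow, and put
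$$g_t=X_t\circ f,\qquad|t|\leq t_0.$$

The chain recurrent set is upper semicontinuous, and dominated splittings persist and vary continuously \cite[Appendix B]{BDV}. So if the neighborhoods and $t_0$ are small enough, the following holds. Each $g_t$ is Kupka--Smale and conjugate to $f$. The set $R(g_t)$ is the disjoint union of a hyperbolic set in $U^h$ and an invariant set $R^c_t\subset U^c$. The splitting $E^s\oplus E^c\oplus E^u$ for $g_t$ and the vector $e$ depend continuously on $(t,x)$ in the compact set
$$Z=\{(t,x):|t|\leq t_0,\ x\in R^c_t\}.$$

At a point of $Z$ we write $v=v^s+v^ce+v^u$ and $\|v\|=\max\{|v^s|,|v^c|,|v^u|\}$. Define $\lambda_t(x)>0$ by $Tg_t(e(x))=\lambda_t(x)e(g_t(x))$. We may assume that there are constants $\kappa<1<l$ such that on $Z$ we have $X^c\geq1$, $l^{-1}\leq\lambda_t\leq l$, and
\begin{equation}\label{E:adapted}
\begin{aligned}
|Tg_tv|&\leq\kappa\min\{1,\lambda_t\}|v|&&\text{for }v\in E^s,\\
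|Tg_tv|&\geq\kappa^{-1}\max\{1,\lambda_t\}|v|&&\text{for }v\in E^u.
\end{aligned}
\end{equation}
The \emph{center exponent} of a $g_t$-invariant probability measure $\nu$ on $R^c_t$ is $\chi^c(\nu)=\int\log\lambda_t\,d\nu$.

Let $t<t'$ and $\tau=t'-t$. Suppose that $H$ is a homeomorphism close to the identity with $Hg_t=g_{t'}H$. For $x\in R^c_t$ put
$$v(x)=\exp_x^{-1}H(x),\qquad u(x)=v(x)^c.$$
Since $g_{t'}=X_\tau\circ g_t$, Taylor's formula gives
\begin{equation}\label{E:taylor}
v(g_t(x))=Tg_t(v(x))+\tau X(g_t(x))+w(x),\qquad\|w\|\leq\eta\cdot(\|v\|+\tau).
\end{equation}
Here $\eta(x)=\omega(\|v(x)\|+\tau)$, where $\omega$ is a bounded nondecreasing function, independent of $t$, $t'$ and $H$, with $\omega(s)\to0$ as $s\to0$.

\begin{lemma}\label{L:cone}
There exist $\delta_0>0$ and $B\geq1$ such that if $\tau\leq\delta_0$ and $d(H,id)\leq\delta_0$, then $\|v\|\leq|u|+B\tau$ on $R^c_t$.
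\end{lemma}

\begin{proof}
Let $v_n=v(g_t^n(x))$, a bounded sequence, and let $\eta_0$ be an upper bound for $\eta$. We can make $\eta_0$ as small as we wish by reducing $\delta_0$. For small $\eta_0$, \eqref{E:taylor} shows that $\|v_{n-1}\|$ is at most a constant times $\|v_n\|+\tau$. Hence, for a constant $C_0$,
$$\|v_{n\pm1}-Tg_t^{\pm1}v_n\|\leq C_0(\tau+\eta_0\|v_n\|).$$
Choose $B$ and $\delta_0$ so that $\gamma=C_0(B^{-1}+\eta_0)$ satisfies $2\gamma<\kappa^{-1}-1$.

Suppose that $a=\|v_n\|>|v_n^c|+B\tau$. Then both errors above are at most $\gamma a$, and $a$ equals $|v^u_n|$ or $|v^s_n|$. Assume that $a=|v_n^u|$, and let $m=\max\{1,\lambda_t(g_t^n(x))\}$. By \eqref{E:adapted},
\begin{align*}
|v^u_{n+1}|&\geq(\kappa^{-1}m-\gamma)a>(m+\gamma)a,\\
|v^s_{n+1}|&\leq(1+\gamma)a,\\
|v^c_{n+1}|+B\tau&\leq m(|v^c_n|+B\tau)+\gamma a<(m+\gamma)a.
\end{align*}
So the same situation holds at time $n+1$, and the norm has grown by a factor at least $\kappa^{-1}-\gamma>1$. Repeating this contradicts boundedness. If $a=|v^s_n|$, the same argument applies in backward time.
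\end{proof}

Reduce $\delta_0$ so that $\eta_0(B+1)\leq\frac12$ and $\eta_0\leq\frac1{2l}$, and put $D=1+4lB$.

\begin{lemma}\label{L:sign}
Suppose that $\tau\leq\delta_0$ and $d(H,id)\leq\delta_0$. Let $\mathcal C\subset R^c_t$ be a chain recurrence class of $g_t$. Then $u$ has a constant sign $\sigma=\pm1$ on $\mathcal C$, and on $\mathcal C$ we have
\begin{equation}\label{E:size}
|u|\geq\frac{\tau}{4l},\qquad\|v\|\leq D|u|.
\end{equation}
Every invariant probability measure $\nu$ on $\mathcal C$ satisfies
\begin{equation}\label{E:exponent}
\sigma\chi^c(\nu)\leq2l\int\eta\,d\nu-\log\Big(1+\frac{\tau}{2l\int|u|\,d\nu}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take center components in \eqref{E:taylor}, and use $X^c\geq1$ and Lemma \ref{L:cone}. This gives
\begin{equation}\label{E:forward}
u\circ g_t\geq\lambda_tu-\eta|u|+\frac\tau2.
\end{equation}
So $g_t$ maps the compact set $\mathcal C\cap\{u\geq0\}$ into $\mathcal C\cap\{u\geq\tau/2\}$, which lies in its interior relative to $\mathcal C$. Since $g_t|_{\mathcal C}$ is chain transitive, this set is empty or all of $\mathcal C$. If it is all of $\mathcal C$, then $u\geq\tau/2$ on $\mathcal C$. If it is empty, then \eqref{E:forward} gives $(\lambda_t+\eta)|u|>\tau/2$ on $\mathcal C$. In both cases $|u|\geq\tau/(4l)$, and the second inequality in \eqref{E:size} follows from Lemma \ref{L:cone}.

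Put $b=\tau/(2|u|)$. If $\sigma=1$, then \eqref{E:forward} and $\eta/\lambda_t\leq\frac12$ give
\begin{align*}
\log\frac{|u|\circ g_t}{|u|}&\geq\log(\lambda_t-\eta+b)
\geq\log\lambda_t+\log\Big(1-\frac\eta{\lambda_t}\Big)+\log\Big(1+\frac b{\lambda_t}\Big)\\
&\geq\log\lambda_t-2l\eta+\log\Big(1+\frac bl\Big).
\end{align*}
If $\sigma=-1$, then
\begin{align*}
\log\frac{|u|\circ g_t}{|u|}&\leq\log(\lambda_t+\eta-b)
\leq\log\lambda_t+\frac{\eta-b}{\lambda_t}\\
&\leq\log\lambda_t+2l\eta-\log\Big(1+\frac bl\Big).
\end{align*}
The function $\log|u|$ is continuous on $\mathcal C$, so the left sides have integral zero. Thus in both cases
$$\sigma\chi^c(\nu)\leq2l\int\eta\,d\nu-\int\log\Big(1+\frac{\tau}{2l|u|}\Big)d\nu.$$
For $c>0$ the function $s\mapsto\log(1+c/s)$ is convex on $(0,\infty)$. So \eqref{E:exponent} follows from Jensen's inequality.
\end{proof}

\section{Proof of Theorems \ref{T:holder} and \ref{T:plain}}

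For each $|t|\leq t_0$ choose a homeomorphism $h_t$ with $g_t=h_tfh_t^{-1}$. The choice is arbitrary, and need not be measurable in $t$. Call a set $T$ of parameters a \emph{$\delta$-cluster} if $|t-t'|\leq\delta$ and $\sup_zd(h_t(z),h_{t'}(z))\leq\delta$ for all $t,t'\in T$. The space $C^0(M,M)$ is separable, so for every $\delta>0$ the interval $[-t_0,t_0]$ is a countable union of $\delta$-clusters. If $t<t'$ lie in a $\delta$-cluster and $\delta\leq\delta_0$, then Lemma \ref{L:sign} applies to $H=h_{t'}h_t^{-1}$.

\begin{lemma}\label{L:index}
Periodic points in the same chain recurrence class of $f$ have the same stable dimension.
\end{lemma}

\begin{proof}
Let $p,q$ be such points, with common period $n$. The set $\{(t,x)\in Z:g_t^n(x)=x\}$ is compact. The center exponent is continuous on it, and nowhere zero because every $g_t$ is Kupka--Smale. So its absolute value is at least some $\chi_0>0$. Choose $\delta\leq\delta_0$ so small that $2l\eta<\chi_0$ for all pairs in a $\delta$-cluster. Some $\delta$-cluster contains two parameters $t<t'$.

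The points $h_t(p)$ and $h_t(q)$ lie in one chain recurrence class $\mathcal C$ of $g_t$. The dimensions of the invariant bundles are constant on $\mathcal C$. If $\mathcal C\subset U^h$, the two points therefore have the same stable dimension. Otherwise \eqref{E:exponent} gives $\sigma\chi^c<\chi_0$, hence $\sigma\chi^c<0$, for both periodic orbits. So their center exponents have the same sign, and again the stable dimensions agree. By invariance of domain, the conjugacy $h_t$ preserves stable dimensions.
\end{proof}

\begin{lemma}\label{L:ae}
Let $\mu$ be an ergodic measure of $f$. Then $\nu_t=(h_t)_*\mu$ is a hyperbolic measure of $g_t$ for Lebesgue almost every $t$.
\end{lemma}

\begin{proof}
Let $\delta\leq\delta_0$ be a small constant, specified below. Let $T$ be a nonempty $\delta$-cluster such that $\nu_t$ is nonhyperbolic for every $t\in T$. It suffices to show that $T$ has outer measure zero. For $t\in T$, the measure $\nu_t$ is supported in one chain recurrence class in $R^c_t$, and $\chi^c(\nu_t)=0$. Fix $s\in T$, and define the bounded function
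$$\Phi(t)=\int\big(\exp^{-1}_{h_s(z)}h_t(z)\big)^c\,d\mu(z),\qquad t\in T.$$
Here the center component is taken for the splitting of $g_s$ at $h_s(z)$.

Let $t<t'$ be in $T$, and let $\tau,v,u$ be as in Section 4 for $H=h_{t'}h_t^{-1}$. For $z\in\supp\,\mu$, the points $h_s(z)$, $h_t(z)$, $h_{t'}(z)$ are $\delta$-close, and the splitting is uniformly continuous on $Z$. Hence, at $x=h_t(z)$, the difference of the integrands of $\Phi(t')$ and $\Phi(t)$ equals $u(x)+o(1)\|v(x)\|$, where $o(1)\to0$ uniformly as $\delta\to0$. We fix $\delta$ so that this $o(1)$ is at most $1/(2D)$. By \eqref{E:size} the error is then at most $|u|/2$. Since $u$ has constant sign on the support of $\nu_t$,
\begin{equation}\label{E:Phi}
|\Phi(t')-\Phi(t)|\geq\frac12\int|u|\,d\nu_t\geq\frac{\tau}{8l}.
\end{equation}

Let $K>0$. We claim that there is $\tau_K\in(0,1)$ such that
\begin{equation}\label{E:large}
\int|u|\,d\nu_t>K\tau\qquad\text{whenever }\tau\leq\tau_K.
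\end{equation}
Indeed, suppose that $\int|u|\,d\nu_t\leq K\tau$. Then $\int\|v\|\,d\nu_t\leq DK\tau$, and Markov's inequality gives
$$\int\eta\,d\nu_t\leq\omega(\sqrt\tau+\tau)+\eta_0DK\sqrt\tau.$$
The right side tends to $0$ with $\tau$. On the other hand, \eqref{E:exponent} and $\chi^c(\nu_t)=0$ give
$$2l\int\eta\,d\nu_t\geq\log\Big(1+\frac1{2lK}\Big).$$
These two bounds are incompatible for small $\tau$, which proves \eqref{E:large}.

Let $J$ be a bounded interval containing $\Phi(T)$. Cover $J$ by intervals $I$ of length $\tau_K/(8l)$ and of total length at most $|J|+1$. Suppose that $\Phi(t)$ and $\Phi(t')$ lie in the same $I$. Then $|t-t'|\leq\tau_K$ by \eqref{E:Phi}, and so $|t-t'|\leq2|I|/K$ by \eqref{E:Phi} and \eqref{E:large}. Thus $T$ has outer measure at most $2(|J|+1)/K$. Since $K$ is arbitrary, the lemma follows.
\end{proof}

We also need the closing lemma for hyperbolic measures, in the following form \cite[Proposition 1.4]{Cr}. Let $\nu$ be a hyperbolic ergodic measure of a $C^1$ diffeomorphism, and suppose that its splitting into stable and unstable Oseledets spaces is dominated. Then there are homoclinically related periodic orbits that converge to $\supp\,\nu$ in the Hausdorff topology, and whose measures converge to $\nu$ in the weak$^*$ topology. In particular these orbits lie in the chain recurrence class of $\nu$. The domination hypothesis holds for every hyperbolic ergodic measure of $g_t$.

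\begin{proof}[Proof of Theorem \ref{T:plain}]
Assertion (i) is Lemma \ref{L:index}. For (ii), let $\mu$ be ergodic. By Lemma \ref{L:ae} there is $t$ such that $\nu_t$ is hyperbolic. Let $q_m$ be periodic points of $g_t$ whose orbits are given by the closing lemma for $\nu_t$. The orbits of $p_m=h_t^{-1}(q_m)$ lie in the class of $\mu$, and their measures converge to $\mu$.

If $f$ is AS, then clearly $\inf_p\chi(p,f)>0$. Conversely, suppose that this infimum is positive. If $\mu$ is an ergodic measure on $R^c_0$, the center exponents of the points $p_m$ converge to $\chi^c(\mu)$. So $\chi^c(\mu)\neq0$, and all ergodic measures of $f$ are hyperbolic.

It remains to deduce that $f$ is AS from the hyperbolicity of all its ergodic measures. Let $\mathcal C\subset R^c_0$ be a chain recurrence class. By (i) and (ii), the center exponents of all ergodic measures on $\mathcal C$ have the same sign. Hence $\int\log\lambda_0\,d\mu$ has this sign for every invariant probability measure on $\mathcal C$. It follows that $E^c$ is uniformly contracted or uniformly expanded on $\mathcal C$. The same behavior holds on the maximal invariant set of some neighborhood of $\mathcal C$. A Hausdorff limit of chain recurrence classes is chain transitive, so every class that comes sufficiently close to $\mathcal C$ lies in that neighborhood. By compactness, $R(f)$ is hyperbolic. Thus $f$ satisfies Axiom A, and it is AS by Robinson's theorem quoted in Section 2.
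\end{proof}

\begin{proof}[Proof of Theorem \ref{T:holder}]
The hypothesis implies that $f$ is $C^r$ structurally stable. After reducing $t_0$, we can choose every $h_t$ with H\"older inverse. By the last paragraph of the preceding proof, it suffices to show that every ergodic measure $\mu$ on $R^c_0$ has $\chi^c(\mu)\neq0$.

Take $t$, $q_m$ and $p_m$ as in that proof, and let $\theta>0$ be a H\"older exponent of $h_t^{-1}$. There is $\chi_1>0$ with $\chi(q_m,g_t)\geq\chi_1$ for large $m$. Indeed, the exponents along $E^s$ and $E^u$ are bounded away from zero, and the center exponents, if there is a center, converge to $\chi^c(\nu_t)\neq0$.

For a hyperbolic periodic point $p$ of a $C^1$ diffeomorphism $f$, the largest negative Lyapunov exponent, if there is one, equals
$$\sup_{y\in W^s(p)}\ \limsup_{n\to+\infty}\frac1n\log d(f^n(y),f^n(p)).$$
The supremum is attained at the points outside the corresponding strong stable manifold \cite{HPS}. For $y\in W^s(p_m)$ we have $h_t(y)\in W^s(q_m)$ and
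$$d(f^n(y),f^n(p_m))\leq\mathrm{const}\cdot d\big(g_t^n(h_t(y)),g_t^n(q_m)\big)^\theta.$$
So all negative exponents of $p_m$ are at most $-\theta\chi_1$. The same argument for the inverse maps shows that all positive exponents are at least $\theta\chi_1$. Since $f$ is Kupka--Smale, $p_m$ has no zero exponent. The center exponents of the points $p_m$ converge to $\chi^c(\mu)$, and therefore $|\chi^c(\mu)|\geq\theta\chi_1>0$. This proves Theorem \ref{T:holder}.
\end{proof}

\end{document}
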